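\documentclass[a4paper]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{disclaimer}[theorem]{Disclaimer}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\chr}{\operatorname{char}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\tG}{\tilde{G}}
\newcommand{\ep}{\varepsilon}

\title[Bounded cohomology via weak approximation]{On bounded cohomology of Hamiltonian diffeomorphism groups via weak approximation}
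\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hamiltonian diffeomorphism; quasi-morphism; bounded cohomology; spectral invariant; generating function; symplectic homogenization.}

\begin{document}

\begin{abstract}
We prove a weak approximation theorem for Hamiltonian diffeomorphisms: on a closed rational strongly semipositive symplectic manifold of dimension at least four, spectral invariants over fields of different characteristics can be prescribed independently, up to an arbitrarily small error.
It follows that the Calabi quasi-morphisms attached to different primes are linearly independent.
Hence the second bounded cohomology of the Hamiltonian diffeomorphism group is infinite-dimensional whenever the quantum homology has a field summand.
In particular, $\Ham(\CC P^n)$ carries an infinite-dimensional space of homogeneous quasi-morphisms for every $n$.
\end{abstract}

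\maketitle

\section{Key Theorems}\label{sec:key}

Let $(M,\omega)$ be a closed connected symplectic manifold of dimension $2n$.
We write $G=\Ham(M,\omega)$ and denote its universal covering by $\pi\colon\tG\to G$.
For a group $\Gamma$, let $Q(\Gamma)$ be the space of homogeneous quasi-morphisms on $\Gamma$.
Kawasaki and Maruyama \cite{KM} identified $Q(\tG)/\pi^*Q(G)$ with the space of bounded characteristic classes of foliated $G$-bundles in degree two, and constructed an injection
\[
  \mathfrak{d}_b\colon Q(\tG)\to H_b^2(G;\RR).
\]
With Shelukhin's quasi-morphism \cite{Sh14}, this gave $H_b^2(G;\RR)\neq0$.
The subject of this paper is the size of these spaces.

When $M$ is simply connected and $n\geq2$, the main source of quasi-morphisms is Floer theory.
From now on, $M$ is assumed to be rational and strongly semipositive (see Disclaimer \ref{disc}); all monotone manifolds are of this kind.
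For a field $\KK$ and a non-zero class $a$ in the quantum homology $QH(M;\KK)$, let $c_{\KK}(a,\cdot)\colon\tG\to\RR$ be the spectral invariant.
The formula
\[
  \|g\|_{\KK}=\max\{c_{\KK}([M],g),\,c_{\KK}([M],g^{-1})\}
\]
defines a conjugation-invariant pseudo-norm on $\tG$, and
\begin{equation}\label{eq:lip}
  |c_{\KK}(a,g)-c_{\KK}(a,g')|\leq\|g^{-1}g'\|_{\KK}.
\end{equation}
Our main theorem says that these pseudo-norms are independent of each other.

\begin{theorem}[Weak approximation]\label{thm:main}
  Assume $\dim M\geq4$, and let $\KK_1,\dots,\KK_r$ be fields of pairwise different characteristics.
  For any $g_1,\dots,g_r\in\tG$ and any $\ep>0$, there is an element $g\in\tG$ such that
  \[
    \|g^{-1}g_i\|_{\KK_i}<\ep\qquad(i=1,\dots,r).
  \]
  In particular, $|c_{\KK_i}(a,g)-c_{\KK_i}(a,g_i)|<\ep$ for all $i$ and all non-zero $a\in QH(M;\KK_i)$.
\end{theorem}

By the work of Entov and Polterovich, a direct summand of $QH(M;\KK)$ which is a field defines a \emph{Calabi quasi-morphism} on $\tG$ (Theorem \ref{thm:EP}).
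If such a summand exists over $\CC$, then one exists over $\FF_p$ for all but finitely many primes $p$ (Lemma \ref{lem:modp}).
We choose one for each of these primes and denote its quasi-morphism by $\mu_p$.
We write $D(\mu)$ for the defect of $\mu$.

\begin{theorem}\label{thm:qm}
  Assume that $\dim M\geq4$ and that $QH(M;\CC)$ has a field summand.
  \begin{enumerate}
    \item Every finite real linear combination of the $\mu_p$ satisfies
    \[
      D\Big(\sum_pa_p\mu_p\Big)=\sum_p|a_p|\,D(\mu_p),
    \]
    and the $\mu_p$ are linearly independent.
    \item The space $H_b^2(\Ham(M,\omega);\RR)$ is infinite-dimensional.
    \item If $M$ is monotone, then all differences $\mu_p-\mu_q$ descend to $G$.
    Hence $Q(\Ham(M,\omega))$ is infinite-dimensional.
  \end{enumerate}
\end{theorem}

The quantum homology of $\CC P^n$ is a field, and the case of $\CC P^1$ is due to Gambaudo and Ghys \cite{GG}.
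So we obtain the following.

\begin{corollary}\label{cor:CPn}
  For every $n\geq1$, the spaces $Q(\Ham(\CC P^n))$ and $H_b^2(\Ham(\CC P^n);\RR)$ are infinite-dimensional.
\end{corollary}

\begin{remark}
  Theorem \ref{thm:main} is named after the classical fact that $\mathbb{Q}$ is dense in any finite product of its distinct completions.
  It needs no hypothesis on the quantum product.
  Theorem \ref{thm:qm} does need one: our method produces no quasi-morphism on a manifold such as $T^{2n}$.
\end{remark}

\section{Applications to symplectic geometry}\label{sec:appl}

\subsection{Quasi-morphisms on Hamiltonian diffeomorphism groups}

For closed manifolds, we are aware of three earlier sources of infinite families of quasi-morphisms (see \cite{PR} for background).
\begin{itemize}
  \item Braids, when $M$ is a surface \cite{GG}.
  \item Quasi-morphisms on the fundamental group of $M$ \cite{Pol06}.
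  For recent results in all degrees based on these first two sources, see \cite{Br}.
  \item Bulk deformations of Floer theory, for special manifolds such as $S^2\times S^2$, $(\CC P^1)^{2m}$ and certain toric blow-ups (\cite{FOOO}, \cite{Bor}, \cite{Via}).
  There the quasi-morphisms are told apart by continua of disjoint non-displaceable Lagrangian tori.
\end{itemize}
As far as we know, none of them gives an infinite family for $\CC P^n$ with $n\geq2$.

The closest work to ours is that of Kawamoto and Shelukhin \cite{KaS}.
They found that the Calabi quasi-morphism of $\CC P^n$ can depend on the characteristic, using disjoint Lagrangian submanifolds whose Floer homologies are non-zero over different fields.
Dependence on coefficients is also known for finite-dimensional minimax values (see \cite{Wei}) and for Weinstein subdomains \cite{LS}.
Our construction takes place in a Darboux ball.
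Thus it separates all characteristics, and it requires no Lagrangian submanifold of $M$.

Here are some manifolds covered by Theorem \ref{thm:qm}.

\begin{example}
  Complex Grassmannians have semisimple quantum homology (see \cite{EP03}), and the quantum homology of any monotone toric manifold has a field summand (\cite{OT}, \cite{Gal}).
  Hence $Q(\Ham(M,\omega))$ is infinite-dimensional for all of these manifolds.
\end{example}

\begin{example}
  Let $M$ be a small one-point blow-up of $T^{2n}$, where $n\geq2$.
  It is monotone on $\pi_2(M)$, and its quantum homology has a field summand by an observation of McDuff (see \cite{EP08}).
  Hence $Q(\Ham(M,\omega))$ is infinite-dimensional, although $\pi_1(M)$ is abelian.
\end{example}

\subsection{Characteristic classes and the Hofer metric}

Let $M$ be monotone and let $I\colon\pi_1(G)\to\RR$ be Polterovich's mixed action--Maslov homomorphism \cite{Pol97}.
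Like every homomorphism on $\pi_1(G)$, it defines a characteristic class of Hamiltonian fibrations in degree two.

\begin{corollary}\label{cor:class}
  Let $M$ be a monotone manifold satisfying the assumptions of Theorem \ref{thm:qm}.
  \begin{enumerate}
    \item The classes $\mathfrak{d}_b(\mu_p)\in H_b^2(G;\RR)$ are linearly independent.
    They all represent the same characteristic class of foliated $G$-bundles, namely the one defined by $I$ (up to the sign convention).
    \item For every $r$, there is a quasi-isometric embedding of the metric space $\ZZ^r$ into $G$ with the Hofer metric.
  \end{enumerate}
\end{corollary}

\begin{disclaimer}\label{disc}
  We call $M$ \emph{rational} if $\omega(\pi_2(M))\subset\varpi\ZZ$ for some $\varpi>0$.
  We call it \emph{strongly semipositive} if no $A\in\pi_2(M)$ satisfies both $\omega(A)>0$ and $2-n\leq c_1(A)<0$; this is automatic in dimension four.
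  Both conditions are in force throughout, so classical Floer theory is available over every field.
  \emph{Monotone} means that $[\omega]$ is a positive multiple of $c_1$ on $\pi_2(M)$.
\end{disclaimer}

\subsection{Organization of the paper}

Section \ref{sec:prel} recalls the tools.
In Section \ref{sec:seed}, we construct a Lagrangian submanifold of $T^*T^n$ whose minimax values depend on the characteristic.
In Section \ref{sec:homog}, we make this discrepancy grow linearly under iteration and then rescale.
The outcome is a sequence of Hamiltonian diffeomorphisms of a ball which has different limits over two fields.
In Section \ref{sec:closed}, we move this sequence into $M$ and prove Theorem \ref{thm:main}.
Theorem \ref{thm:qm} and Corollary \ref{cor:class} are proved in Section \ref{sec:qm}.

\section{Preliminaries}\label{sec:prel}

\subsection{Quasi-morphism and bounded cohomology}

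A \emph{homogeneous quasi-morphism} on a group is a real-valued function $\mu$ such that $\mu(g^k)=k\mu(g)$ for all $k\in\ZZ$ and the \emph{defect} $D(\mu)=\sup_{f,g}|\mu(fg)-\mu(f)-\mu(g)|$ is finite.
It is additive on commuting elements.
Since $\pi_1(G)$ is central in $\tG$, an element of $Q(\tG)$ descends to $G$ if it vanishes on $\pi_1(G)$.

By Banyaga's theorem \cite{Ban}, $G$ is simple and $\tG$ is perfect.

\begin{theorem}[\cite{KM}]\label{thm:KM}
  There is an injective linear map $\mathfrak{d}_b\colon Q(\tG)\to H_b^2(G;\RR)$.
  The ordinary cohomology class of $\mathfrak{d}_b(\mu)$ is, up to a universal sign, the characteristic class defined by the homomorphism $\mu|_{\pi_1(G)}$.
\end{theorem}

\subsection{Spectral invariants}

We denote by $QH(M;\KK)$ the even part of the quantum homology.
It is a finite-dimensional commutative algebra over the field $\KK((s))$, where $s$ has symplectic area $\varpi$.
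For a Hamiltonian $H$, let $HF^{(a,b)}(H)$ be the Floer homology of contractible orbits in the action window $(a,b)$.
The spectral invariant $c_{\KK}(u,H)$ is the infimum of the action levels at which the class $u$ is represented.
It is continuous in $H$ for the uniform norm.
Using Hamiltonians of mean zero, we regard it as a function on $\tG$.
This function is conjugation-invariant and $1$-Lipschitz for the Hofer pseudo-metric, and it satisfies
\[
  c_{\KK}([M],\id)=0,\qquad c_{\KK}(u*u',gg')\leq c_{\KK}(u,g)+c_{\KK}(u',g')
\]
(see \cite{Sch}, \cite{Oh}, \cite[Section 12.4]{MS}).
The properties of $\|\cdot\|_{\KK}$ stated in Section \ref{sec:key} follow from these.

\begin{theorem}[\cite{EP03}, \cite{Ost}, \cite{EP08}]\label{thm:EP}
  Let $e$ be the unit of a field summand of $QH(M;\KK)$.
  Then $\mu(g)=\lim_{k\to\infty}c_{\KK}(e,g^k)/k$ is a homogeneous quasi-morphism on $\tG$.
  On isotopies supported in a displaceable ball, it is a non-zero multiple of the Calabi homomorphism.
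\end{theorem}

This theorem holds over any base field; for the duality used in its proof in this generality, see \cite{Ush}.

For the torus $T^{2n}=\RR^{2n}/\ZZ^{2n}$, let $c_+(H)$ and $c_-(H)$ be the spectral invariants of the fundamental class and of the point class.
We use the following facts.
\begin{itemize}
  \item[(T1)] The difference $\gamma_{\KK}(\psi)=c_+(H)-c_-(H)$ depends only on the time-one map $\psi$ of $H$.
  It is a norm on $\Ham(T^{2n})$, invariant under conjugation by symplectomorphisms and bounded by the Hofer norm \cite{Sch}.
  \item[(T2)] In the barcode of $H$, the infinite bars start in $[c_-(H),c_+(H)]$, and the finite bars have length at most $\gamma_{\KK}(\psi)$ \cite{KiS}.
  \item[(T3)] If $H$ is supported in a displaceable ball, then $c_-(H)\leq0\leq c_+(H)$.
  Indeed, $c_+$ and $-c_-$ are subadditive, and they are bounded on the iterates of $H$ by the energy--capacity inequality.
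\end{itemize}

\subsection{Generating functions}

Let $B$ be a closed connected oriented manifold and $E$ a Euclidean space.
A smooth function $S\colon B\times E\to\RR$ is \emph{admissible} if there is a non-degenerate quadratic form $q$ on $E$ such that the fiber derivative $\partial_\zeta(S-q)$ is bounded.
For $T$ sufficiently large, put
\[
  H^t(S)=H_*(\{S<t\},\{S<-T\};\KK).
\]
Then $H^\infty(S)$ is $H_*(B;\KK)$ shifted by the index of $q$.
Let $c_+(S)$ (resp.\ $c_-(S)$) be the infimum of those $t$ for which the fundamental class (resp.\ the point class) comes from $H^t(S)$.
We write $c_\pm(S;\KK)$ to show the field, $c(S)$ if $B$ is a point, and $S|_C$ for the restriction of $S$ to $C\times E$.

Let $\beta(S)$ be the supremum of the lengths of the finite bars.
Equivalently, it is the infimum of those $\delta\geq0$ such that, for all $t$, every class in $H^t(S)$ which vanishes in $H^\infty(S)$ vanishes in $H^{t+\delta}(S)$.
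We set
\[
  \|S\|=\max\{|c_-(S)|,\,|c_+(S)|,\,\beta(S)\}.
\]

We say that $S$ \emph{generates} a Lagrangian submanifold $L\subset T^*B$ if $\partial_\zeta S=0$ is a regular equation and $(b,\zeta)\mapsto(b,\partial_bS)$ maps its solution set diffeomorphically onto $L$.
Let $O$ be the zero section.
The following facts are standard over any field; for (G1)--(G4), see \cite{Vit92} and \cite{The}.
\begin{itemize}
  \item[(G1)] Every non-zero class of $H^\infty(S)$ first appears at a level in $[c_-(S),c_+(S)]$.
  This interval also contains $c(S|_{\{b\}})$ for all $b\in B$.
  Moreover, $c_-(-S)=-c_+(S)$.
  \item[(G2)] By the K\"unneth formula, the sum $S\boxplus S'$ over $B\times B'$ satisfies $c_+(S\boxplus S')=c_+(S)+c_+(S')$ and $\beta(S\boxplus S')\geq\beta(S)$.
  \item[(G3)] If $L$ is Hamiltonian isotopic to $O$, then an admissible function generating $L$ is unique up to stabilization, fiber-preserving diffeomorphism and addition of a constant.
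  \item[(G4)] For a compactly supported Hamiltonian isotopy of $T^*B$ with time-one map $\varphi$, put $\ell(\varphi)=c_+(S)$, where $S$ generates $\varphi(O)$ and its critical values are the actions of the corresponding chords.
  Then $\ell(\varphi\psi)\leq\ell(\varphi)+\ell(\psi)$.
  \item[(G5)] Let $\psi\in\Ham(T^{2n})$, and let $(x,y)\mapsto(X,Y)$ be its lift to $\RR^{2n}$ along a Hamiltonian isotopy.
  If an admissible function $S$ generates the graph
  \[
    \{(X,y;\,Y-y,\,x-X)\}\subset T^*T^{2n},
  \]
  then $\gamma_{\KK}(\psi)=c_+(S;\KK)-c_-(S;\KK)$.
\end{itemize}
Fact (G5) combines two comparisons.
The first is between Hamiltonian Floer theory and the Lagrangian Floer theory of the diagonal \cite{LZ}, which we lift to the covering $T^*T^{2n}$ of $T^{2n}\times T^{2n}$.
The second is between Floer theory in a cotangent bundle and generating functions (\cite{MO}, \cite{Mil}).

We also need two lemmas.

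\begin{lemma}\label{lem:deform}
  Let $S_\tau$ $(0\leq\tau\leq1)$ be a smooth family of admissible functions whose quadratic forms $q_\tau$ depend smoothly on $\tau$.
  Assume that $\partial_\zeta(S_\tau-q_\tau)$ and $\partial_\tau S_\tau/(1+|\zeta|^2)$ are uniformly bounded.
  \begin{enumerate}
    \item If $\partial_\tau S_\tau\leq\kappa$ at every critical point of every $S_\tau$, then $c_\pm(S_1)\leq c_\pm(S_0)+\kappa$.
    \item If $|\partial_\tau S_\tau|\leq\kappa$ at these points, then $\|S_1\|\leq\|S_0\|+2\kappa$.
  \end{enumerate}
  In particular, $c_\pm(S_\tau)$ are continuous in $\tau$.
\end{lemma}

\begin{proof}
  Let $\kappa'>\kappa$.
  Outside a compact set, $|\nabla S_\tau|$ is bounded below by a positive multiple of $|\zeta|$.
  Hence $\partial_\tau S_\tau-\lambda|\nabla S_\tau|^2<\kappa'$ everywhere if $\lambda$ is large.
  The flow of $-\lambda\nabla S_\tau$ is complete.
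  It induces maps $H^t(S_0)\to H^{t+\kappa'}(S_1)$ which respect the identifications at $t=\infty$, and (1) follows.

  In case (2), we can also run $\tau$ backwards.
  Turning back at an intermediate value of $\tau$ gives homotopies from the two composites to the inclusions.
  Thus the two persistence modules are $\kappa'$-interleaved, which gives (2).
\end{proof}

The next lemma is a form of the inverse reduction inequality of Viterbo \cite{Vit22}; see also \cite{GV}.

\begin{lemma}\label{lem:fiber}
  Let $S$ be admissible over $B_1\times B_2$, and assume that $S-q$ has bounded derivative along $B_1$.
  Put $d=\dim B_1$ and $S_b=S|_{\{b\}\times B_2}$.
  Then
  \[
    \|S\|\leq2(d+1)\sup_{b\in B_1}\|S_b\|.
  \]
\end{lemma}

\begin{proof}
  Let $\delta>\sup_b\|S_b\|$.
  For an open set $U\subset B_1$, let $Z_U=U\times B_2\times E$ and $Z_U^t=Z_U\cap\{S<t\}$.
  Say that $U$ has \emph{depth} $j$ if the maps
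  \[
    H_*(Z_U,Z_U^t)\to H_*(Z_U,Z_U^{t+j\delta}),\qquad
    H_*(Z_U^{-t-j\delta},Z_U^{-T})\to H_*(Z_U^{-t},Z_U^{-T})
  \]
  vanish for all $t\geq0$.

  For the function $S_b$, the analogous maps vanish for every shift larger than $\|S_b\|$, by (G1) and the exact sequence of a triple.
  If $U$ lies in a sufficiently small ball around $b$, then $S$ is uniformly close to $S_b$ on $Z_U$.
  So the maps above with $j=1$ factor through those for $S_b$, tensored with $H_*(U;\KK)$.
  Hence every open set of small diameter has depth $1$, and so does every disjoint union of such sets.

  Cover $B_1$ by $d+1$ open sets $U_1,\dots,U_{d+1}$, each of which is such a disjoint union.
  Suppose that $U=U_1\cup\dots\cup U_j$ has depth $j$.
  Both $U_{j+1}$ and $U\cap U_{j+1}$ have depth $1$.
  By the Mayer--Vietoris sequence, a class for $U\cup U_{j+1}$ becomes a sum of classes for $U$ and $U_{j+1}$ after a shift by $\delta$.
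  So $U\cup U_{j+1}$ has depth $j+1$, and by induction $B_1$ has depth $d+1$.

  Put $\Delta=(d+1)\delta$.
  The vanishing of the first map shows that $c_+(S)\leq\Delta$ and that a finite bar meets $[0,\infty)$ in length at most $\Delta$.
  The vanishing of the second shows that $c_-(S)\geq-\Delta$ and that a bar meets $(-\infty,0]$ in length at most $\Delta$.
\end{proof}

\section{Construction of a Lagrangian submanifold}\label{sec:seed}

In this section and the next, we fix $n\geq2$, a prime $p$, and two fields $\KK$, $\KK'$ with
\[
  \chr\KK=p\neq\chr\KK'.
\]
We write $(x,y)$ for the coordinates of $T^*T^n=T^n\times\RR^n$ and put $R=1/100$.

\begin{proposition}\label{prop:seed}
  There exist a Hamiltonian isotopy of $T^*T^n$ with compact support in $\{|y|<R\}$ and a contractible embedded circle $C\subset T^n$ with the following property.
  If $\varphi$ is the time-one map and $S$ is an admissible function generating $\varphi(O)$, then
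  \[
    c_+(S|_C;\KK)>c_+(S;\KK').
  \]
\end{proposition}

\begin{proof}
  By (G3), it suffices to find one such $S$.
  We may rescale $x$ and multiply $S$ by a small positive constant.
  Hence we may work on $T^n=\RR^n/l\ZZ^n$ with $l$ large, and any compact support will do.

  \smallskip
  \emph{Step 1: two plane curves.}
  Consider the function
  \[
    k(s,\sigma)=\sin2s+\sin2\sigma-4\cos s\sin\sigma\qquad(s,\sigma\in\RR/2\pi\ZZ).
  \]
  On the diagonal $s=\sigma$, we have $k=0$ and $\partial_sk=2\cos2\sigma+4\sin^2\sigma=2$.
  So there is $\delta\in(0,1)$ such that
  \begin{equation}\label{eq:k}
    k(\sigma-\delta,\sigma)<-\delta,\qquad k(\sigma+\delta,\sigma)>\delta\qquad\text{for all }\sigma.
  \end{equation}
  Choose $\eta>0$ with $(2\pi p+4)\eta<\delta/2$.
  Let $C\subset\RR^2\times\{0\}\subset\RR^n$ be the thin ellipse
  \[
    x(s)=(\cos s,\,\eta\sin s).
  \]

  In the same plane, take the arc $\{(4\sin t,t)\mid\pi/2\leq t\leq\pi/2+2\pi p\}$.
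  Join its endpoints by two horizontal segments and one vertical segment with first coordinate $4+\eta/2$.
  This gives a simple closed curve $C'$.
  The parameter $t$, extended by the constant $\pi/2$ over the three segments, is a map $C'\to\RR/2\pi\ZZ$ of degree $p$.
  By extending and smoothing it, we obtain a bounded open neighborhood $W\subset\RR^n$ of $C'$ and a smooth map $\sigma\colon W\to\RR/2\pi\ZZ$ with the following properties:
  $W$ deformation retracts to $C'$, the map $\sigma|_{C'}$ has degree $p$, and
  \[
    |\xi_1-4\sin\sigma(\xi)|<\eta,\qquad|\xi_2|<2\pi p+3\qquad(\xi\in W).
  \]
  It follows that
  \begin{equation}\label{eq:inner}
    |x(s)\cdot\xi-4\cos s\sin\sigma(\xi)|<\delta/2\qquad(\xi\in W).
  \end{equation}

  \smallskip
  \emph{Step 2: the generating function.}
  Choose a smooth function $V$ on $\RR^n$ which equals $3$ outside $W$ and satisfies
  \[
    V(\xi)\geq\sin2\sigma(\xi)-|\xi|^2/2\quad\text{on }W,\text{ with equality on }C'.
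  \]
  For $l$ large, we regard $V$ as a function on $T^n$ and $C$ as a circle in $T^n$.
  Choose a smooth function $g$ on $T^n$ with $g(x(s))=\sin2s-|x(s)|^2/2$, and put
  \[
    S(x;v)=g(x)+|v|^2/2+V(x-v)\qquad(x\in T^n,\ v\in\RR^n).
  \]
  This function is admissible, with a positive definite quadratic form.
  It generates the image of $O$ under the successive shears
  \[
    (x,y)\mapsto(x,y+\nabla V(x)),\qquad(x,y)\mapsto(x+y,y),\qquad(x,y)\mapsto(x,y+\nabla g(x)).
  \]
  After a cut-off, this image is $\varphi(O)$ for a compactly supported Hamiltonian isotopy.

  Write $\xi=x-v$.
  By \eqref{eq:inner}, we have
  \begin{equation}\label{eq:S}
    \begin{aligned}
      S(x(s);v)&>k(s,\sigma(\xi))-\delta/2&&\text{if }\xi\in W,\\
      S(x(s);v)&<k(s,\sigma(\xi))+\delta/2&&\text{if }\xi\in C'.
    \end{aligned}
  \end{equation}

  \smallskip
  \emph{Step 3: characteristic $p$.}
  Let $(x(s);v)$ be a point of $\Sigma=\{S|_C<\delta/2\}$.
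  Since $g\geq-2$ on $C$, the point $\xi$ lies in $W+l\ZZ^n$.
  If $l$ is large, the term $|v|^2/2$ excludes the non-trivial translates, so $\xi\in W$.
  By \eqref{eq:k} and \eqref{eq:S}, we have $s\neq\sigma(\xi)+\delta$.

  Therefore $s$ and $\sigma(\xi)$ are homotopic as maps $\Sigma\to\RR/2\pi\ZZ$.
  The second map has degree divisible by $p$ on every loop.
  Hence the projection $H_1(\Sigma;\KK)\to H_1(C;\KK)$ is zero, and
  \[
    c_+(S|_C;\KK)\geq\delta/2.
  \]

  \smallskip
  \emph{Step 4: other characteristics.}
  As $\xi$ runs through $C'$, the point with $x=x(\sigma(\xi)-\delta)$ and $v=x-\xi$ traces a loop $\alpha$ in $C\times\RR^n$.
  This loop has degree $p$ over $C$, and it lies in $\{S<-\delta/2\}$ by \eqref{eq:k} and \eqref{eq:S}.
  Take a tubular neighborhood $U\cong C\times D^{n-1}$ of $C$ so thin that the chain $\alpha\times D^{n-1}$ still lies in $\{S<-\delta/2\}$.

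  The boundary of this chain is homologous in $\partial U\times\RR^n$ to $p[\partial U\times\{0\}]$.
  So we can complete the chain to an integral cycle of class $p[T^n]$ in $T^n\times\RR^n$, by adding a chain $z$ which lies over the complement of the interior of $U$.

  Now replace $g$ by $g-\lambda\rho$, where $\rho\geq0$ is smooth and vanishes exactly on $C$.
  This does not change $S|_C$, and for $\lambda$ large it makes $S<-\delta/2$ on $z$.
  Since $p$ is invertible in $\KK'$, we obtain $c_+(S;\KK')\leq-\delta/2$.
\end{proof}

\section{An approximation via homogenization}\label{sec:homog}

\subsection{Discrete action functions}

We use Chaperon's method of broken geodesics \cite{Cha}.
A smooth function $F$ on $T^{2n}$ is called a \emph{letter} if, for each $\tau\in[0,1]$, the equations
\[
  x=X+\tau\,\partial_yF(X,y),\qquad Y=y+\tau\,\partial_xF(X,y)
\]
define a diffeomorphism $(x,y)\mapsto(X,Y)$ of $\RR^{2n}$.
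These maps form a Hamiltonian isotopy.
We denote its endpoint by $\varphi_F$, and we let it act on $T^*T^n$ and on $T^{2n}$ as well.

Every $C^2$-small function is a letter.
Every function $f$ of $y$ alone is a letter, with $\varphi_f(x,y)=(x-\nabla f(y),y)$.
If $F$ is a letter and $k$ is a positive integer, then $F^{(k)}(x,y)=F(kx,y)/k$ is a letter.

For a word $w=(F_1,\dots,F_m)$ of letters, put $\varphi_w=\varphi_{F_m}\cdots\varphi_{F_1}$ and
\[
  S_w(x_0,\dots,x_m,y_1,\dots,y_m)=\sum_{j=1}^m\big(y_j\cdot v_j+F_j(x_j,y_j)\big),\qquad v_j=x_j-x_{j-1}.
\]
With base variable $x_m\in T^n$ and fiber variables $v_j,y_j$, this is an admissible function generating $\varphi_w(O)$.

Let $A_w$ be the restriction of $S_w$ to $\{x_0=x_m\}$, so that
\[
  A_w=\sum_{j=2}^m(y_j-y_1)\cdot v_j+\sum_{j=1}^mF_j(x_j,y_j).
\]
It is admissible, with base variable $(x_m,y_1)\in T^{2n}$ and fiber variables $v_j$ and $y_j-y_1$ $(j\geq2)$.
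Its fiber-critical points correspond bijectively to the orbits $(x,y)\mapsto(X,Y)$ of $\varphi_w$ with $(X,y)=(x_m,y_1)$.
At such a point,
\[
  dA_w=(Y-y)\,dX+(x-X)\,dy.
\]
This has two consequences.
\begin{itemize}
  \item For any smooth function $f$ of $y$, the function $A_w-f(y_1)$ generates the graph of $\varphi_w\varphi_f^{-1}$ in the sense of (G5).
  \item The restriction $A_w^P$ of $A_w$ to $\{y_1=P\}$ generates the embedded Lagrangian submanifold $\varphi_w(T^n\times\{P\})-(0,P)$ of $T^*T^n$.
\end{itemize}

\subsection{Growth under iteration}

Let $\varphi$ and $C$ be as in Proposition \ref{prop:seed}.
Subdividing the isotopy, we write $\varphi=\varphi_{F_m}\cdots\varphi_{F_1}$, where the $F_j$ are $C^2$-small and supported in $\{|y|<R\}$.
We extend the $F_j$ periodically in $y$, and from now on $S$ denotes $S_{(F_1,\dots,F_m)}$.

For $\Lambda>0$, choose a smooth function $h(y)$ on $T^n$ which is supported in $\{|y|<2R\}$ and equals $\Lambda|y|^2/2$ on $\{|y|\leq R\}$.
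Put $w=(h,F_1,\dots,F_m)$ and let $w^N$ be its $N$-fold repetition.
Define
\[
  u_N^{\KK}(P)=c\big(A_{w^N}^P|_{\{0\}};\KK\big)\qquad(P\in T^n),
\]
and define $u_N^{\KK'}$ in the same way.

\begin{proposition}\label{prop:growth}
  If $\Lambda$ is sufficiently large, then
  \[
    \liminf_{N\to\infty}\frac{u_N^{\KK}(0)}{N}>\limsup_{N\to\infty}\frac{u_N^{\KK'}(0)}{N}.
  \]
\end{proposition}

\begin{proof}
  An orbit starting on $O$ stays in $\{|y|<R\}$, so the periodic extension plays no role here.
  Since the letters have compact support, the generating functions $S$ and $A^0_{w^N}$ are normalized by the action.
  We have $\ell(\varphi_h)=0$.
  Thus (G1) and (G4) give
  \begin{equation}\label{eq:upper}
    u_N^{\KK'}(0)\leq N\,c_+(S;\KK').
  \end{equation}

  We now work over $\KK$.
  Let $z^i=(x^i_0,\dots,x^i_m,y^i_1,\dots,y^i_m)$ be the variables of the $i$-th copy of $(F_1,\dots,F_m)$.
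  By definition, $u_N^{\KK}(0)$ is the minimax value of
  \[
    \sum_{i=1}^NS(z^i)+\sum_{i=2}^N\big(\eta_i\cdot(x_0^i-x_m^{i-1})+h(\eta_i)\big)\qquad\text{on }\{x_m^N=0\}.
  \]
  Deform $h$ linearly to the function $\Lambda|y|^2/2$ on $\RR^n$.
  Throughout the deformation, the critical points are orbits starting on $O$, and so they have $|\eta_i|<R$.
  By Lemma \ref{lem:deform} (1), applied in both directions, the minimax value does not change.
  Completing the square in each $\eta_i$ and using (G2), we get
  \[
    u_N^{\KK}(0)=c\Big(\sum_iS(z^i)-q_0\Big),\qquad q_0=\frac1{2\Lambda}\sum_{i=2}^N|x_0^i-x_m^{i-1}|^2.
  \]

  Next we decouple the $N$ copies.
  We have
  \[
    q_0\leq q_1:=\frac1\Lambda\sum_{i=1}^N\big(|x_0^i|^2+|x_m^i|^2\big).
  \]
  Both forms are positive definite on the space of those $(x^i_j)$ for which $x_m^N=0$ and all $v_j^i$ vanish.
  Hence $\sum y_j^i\cdot v_j^i-(1-\tau)q_0-\tau q_1$ is non-degenerate for all $\tau\in[0,1]$.
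  Put $S_\Lambda=S-(|x_0|^2+|x_m|^2)/\Lambda$, regarded as an admissible function over a point.
  By Lemma \ref{lem:deform} (1) and (G2),
  \begin{equation}\label{eq:lower}
    u_N^{\KK}(0)\geq(N-1)\,c(S_\Lambda)+c\big(S_\Lambda|_{\{x_m=0\}}\big).
  \end{equation}

  Finally, lift the contractible circle $C$ to $\RR^n$.
  The restriction $S_\Lambda|_C$ of $S_\Lambda$ to $\{x_m\in C\}$ is admissible over $C$.
  The quadratic form of $-S_\Lambda$ has index $nm$, and so does its restriction to a fiber $\{x_m=\mathrm{const}\}$.
  Therefore the inclusion sends the point class in $H^\infty(-S_\Lambda|_C)$ to a generator of $H^\infty(-S_\Lambda)$.
  This gives $c(-S_\Lambda)\leq c_-(-S_\Lambda|_C)$, that is,
  \[
    c(S_\Lambda)\geq c_+(S_\Lambda|_C).
  \]
  By Lemma \ref{lem:deform}, with $1/\Lambda$ as the parameter, the right-hand side tends to $c_+(S|_C;\KK)$ as $\Lambda\to\infty$.
  The claim now follows from \eqref{eq:upper}, \eqref{eq:lower} and Proposition \ref{prop:seed}.
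\end{proof}

We fix such a $\Lambda$ for the rest of this section.

\subsection{Rescaling}

Let $w_{N,k}$ be the word obtained from $w^N$ by replacing each letter $F$ with $F^{(k)}$.
Let $\psi_{N,k}\in\Ham(T^{2n})$ be the corresponding map.
The following lemma is the part of Viterbo's homogenization theory \cite{Vit23} that we need.
It rests on a uniform spectral bound for tori, first proved by Shelukhin \cite{Sh22}.
Since the field matters to us, we give a proof, using the translation argument of \cite{GV} and \cite{Vit22}.

\begin{lemma}\label{lem:homog}
  There is a constant $C_n$, depending only on $n$, such that
  \[
    \gamma_{\KK}(\psi_{N,k}\varphi_f^{-1})\leq C_n\Big(\frac1k+\sup\Big|\frac{u_N^{\KK}}{k}-f\Big|\Big)
  \]
  for all $N$, $k$ and all smooth functions $f(y)$ on $T^n$.
  The same holds for $\KK'$.
\end{lemma}

\begin{proof}
  Fix $P$ and write $A=A^P_{w_{N,k}}$.
  For $a\in\RR^n$, consider the admissible function
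  \[
    A_a(x;\zeta',\zeta)=A(x+a;\zeta')-A(x;\zeta)
  \]
  over $T^n$.
  At a critical point of $A_0$, the points $(x;\zeta')$ and $(x;\zeta)$ generate the same point of an embedded Lagrangian submanifold, so $\zeta'=\zeta$.
  Thus zero is the only critical value of $A_0$, and $\|A_0\|=0$.

  At the fiber-critical points of $A$, we have $|\partial_xA|=|Y-y|\leq2R\leq1$.
  Lemma \ref{lem:deform} (2) for the family $A_{\tau a}$ therefore gives $\|A_a\|\leq2|a|$.
  As $A$ is $\frac1k\ZZ^n$-periodic in $x$, we conclude that $\|A_a\|\leq2\sqrt n/k$ for every $a$.

  As a function of $(a,x)\in T^n\times T^n$, the family $A_a$ is $A\boxplus(-A)$ after a change of base coordinates.
  By Lemma \ref{lem:fiber},
  \[
    \|A\boxplus(-A)\|\leq4(n+1)\sqrt n/k.
  \]
  By (G1) and (G2), this number bounds both $c_+(A)-c_-(A)$ and $\beta(A)$.
  Moreover, $c(A|_{\{0\}})=u_N^{\KK}(P)/k$ by rescaling, and this value lies in $[c_-(A),c_+(A)]$.
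  Hence
  \[
    \|A-f(P)\|\leq4(n+1)\sqrt n/k+|u_N^{\KK}(P)/k-f(P)|.
  \]
  Now apply Lemma \ref{lem:fiber} to $A_{w_{N,k}}-f(y_1)$, with $B_1$ the torus of the variable $P$.
  The lemma follows from (G5).
\end{proof}

Let $Z=\{|y|\leq2R\}\subset T^{2n}$.

\begin{proposition}\label{prop:two}
  There are a non-zero smooth function $f(y)$, vanishing for $|y|\geq2R$, and a sequence $\psi_i\in\Ham(T^{2n})$ such that
  \[
    \gamma_{\KK'}(\psi_i)\to0,\qquad\gamma_{\KK}(\psi_i\varphi_f^{-1})\to0.
  \]
  Moreover, $|\nabla f|\leq R$, and each $\psi_i$ preserves $Z$ and changes the coordinate $x$ by at most $R$.
\end{proposition}

\begin{proof}
  Let $L=\sup|\nabla h|+\sum_j\sup|\partial_yF_j|$.
  By the formula for $A_w$, the functions $u_N^{\KK}/N$ and $u_N^{\KK'}/N$ are uniformly bounded and $L$-Lipschitz.
  Along a subsequence, they converge uniformly to functions $u$ and $u'$.
  Put $e=u-u'$.
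  Proposition \ref{prop:growth} gives $e(0)>0$.
  If $|P|\geq R$, then $Nh(P)$ is the only critical value of $A^P_{w^N}|_{\{0\}}$, so $e(P)=0$.

  It remains to smooth $e$.
  Call a continuous function $f_0$ on $T^n$ \emph{$d$-realizable} if, for every $\ep>0$, there are a smooth function $f_1$ with $|f_1-f_0|<\ep$ and a map $\psi\in\Ham(T^{2n})$ such that
  \begin{itemize}
    \item $\gamma_{\KK'}(\psi)<\ep$ and $\gamma_{\KK}(\psi\varphi_{f_1}^{-1})<\ep$;
    \item $\psi$ preserves $Z$ and changes $x$ by at most $d$.
  \end{itemize}
  A uniform limit of $d$-realizable functions is $d$-realizable.
  By (T1) and the relation $\varphi_{f_1}\varphi_{f_2}=\varphi_{f_1+f_2}$, the sum of a $d$-realizable and a $d'$-realizable function is $(d+d')$-realizable.

  Let $J$ be a positive integer.
  Take a smooth $L$-Lipschitz function $f'$ close to $u'$ and a large $N$ in our subsequence, and put
  \[
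    \psi=\psi_{N,JN}\,\varphi_{f'/J}^{-1}.
  \]
  Each of the two factors changes $x$ by at most $L/J$.
  Applying Lemma \ref{lem:homog} over both fields, we see that $e/J$ is $(2L/J)$-realizable.
  The map $\psi$ changes $y$ only inside $\{|y|<R\}$.
  Conjugating by a translation in $y$, we see that $e(\,\cdot-a)/J$ is also $(2L/J)$-realizable whenever $|a|\leq R$.

  Use this with $JJ'$ in place of $J$ and add $J'$ terms.
  It follows that the average of any $J'$ of the translates $e(\,\cdot-a)/J$ is $(2L/J)$-realizable.
  Passing to the limit, so is the convolution $f=\rho*e/J$, where $\rho$ is a smooth probability density supported in $\{|a|<R\}$.

  Choose $J\geq2L/R$, and choose $\rho$ so concentrated that $f(0)>0$.
  Since $f$ is smooth and $\gamma_{\KK}$ is bounded by the Hofer norm, we may take $f_1=f$ in the definition of realizability.
\end{proof}

Let $D\subset D'\subset T^{2n}$ be the open balls of radii $3R$ and $4R$ about the origin.
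They are displaceable.

\begin{corollary}\label{cor:ball}
  There are Hamiltonian isotopies $\{\theta_s\}$ and $\{\chi_{i,s}\}$ $(0\leq s\leq1,\ i\geq1)$ starting at the identity, generated by Hamiltonians of mean zero with compact support in $D$, such that $\theta_1\neq\id$ and
  \[
    \max_s\gamma_{\KK'}(\chi_{i,s})\to0,\qquad\max_s\gamma_{\KK}(\chi_{i,s}\theta_s^{-1})\to0\qquad(i\to\infty).
  \]
\end{corollary}

\begin{proof}
  Take $f$ and $\psi_i$ from Proposition \ref{prop:two}.
  The map $\varphi_f$ displaces some small ball in $\{|x|<R,\,|y|<2R\}$.
  Let $\{b_s\}$ be a Hamiltonian isotopy supported in that ball with $b_1\neq\id$, and put
  \[
    \theta_s=\varphi_fb_s\varphi_f^{-1}b_s^{-1},\qquad\chi_{i,s}=\psi_ib_s\psi_i^{-1}b_s^{-1}.
  \]
  Then $\theta_1\neq\id$.
  The Hamiltonians of these commutators have mean zero and are supported in $\{|x|\leq2R,\,|y|\leq2R\}\subset D$.
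  By (T1), we have $\gamma_{\KK'}(\chi_{i,s})\leq2\gamma_{\KK'}(\psi_i)$ and $\gamma_{\KK}(\chi_{i,s}\theta_s^{-1})\leq2\gamma_{\KK}(\psi_i\varphi_f^{-1})$.
\end{proof}

\section{On closed symplectic manifolds}\label{sec:closed}

\subsection{From the torus to $M$}

Multiplying $\omega$ by a positive constant multiplies all spectral invariants by that constant.
So we may assume that the closure of $D'$ is symplectically embedded in $M$.
A Hamiltonian isotopy supported in $D$ then defines an element of $\tG$.

\begin{proposition}\label{prop:local}
  There is $\ep_0>0$ with the following property.
  Let $\KK$ be any field, and let $\{\chi_s\}_{0\leq s\leq1}$ be generated by a Hamiltonian of mean zero with compact support in $D$.
  Suppose that $0<\ep<\ep_0$ and that $\gamma_{\KK}(\chi_s)\leq\ep$ on $T^{2n}$ for all $s$.
  Then the element $\chi\in\tG$ defined by this isotopy satisfies $\|\chi\|_{\KK}\leq5\ep$.
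\end{proposition}

\begin{proof}
  Put $\hbar=\pi R^2/4$ and $\ep_0=\min\{\hbar,\varpi\}/10$.
  The inverse isotopy satisfies the same hypothesis, so it suffices to prove $c_{\KK}([M],\chi)\leq5\ep$.
  Suppose this fails.
  By continuity, some initial segment of the isotopy is generated by a Hamiltonian $H$, supported in $D$, such that
  \[
    c_{\KK}([M],H)=5\ep.
  \]
  Choose numbers $a,a',b,b'$ outside the action spectrum of $H$ on $M$ and its translates by $\varpi\ZZ$, very close to $2\ep,4\ep,6\ep,8\ep$, respectively.
  We compute the natural map
  \begin{equation}\label{eq:window}
    HF^{(a,b)}(H)\to HF^{(a',b')}(H)
  \end{equation}
  on $M$ in two ways.

  First, the map is non-zero.
  Indeed, $[M]$ is represented by a Floer cycle of action less than $b$.
  If its image in $HF^{(a',b')}(H)$ vanished, then $[M]$ would be represented below the level $a'<5\ep$.

  Second, we compare with the torus.
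  Capped orbits outside the support of $H$ have action in $\varpi\ZZ$, which does not meet $[a,b']$.
  So the complex for the window $(a,b')$ is generated by capped orbits in $D$.
  We make these orbits non-degenerate by a small perturbation supported in $D$.
  On $M$ and on $T^{2n}$, we use almost complex structures which agree on $D'$, are standard on $D'\setminus D$, and are generic on $D$.

  A Floer trajectory between two generators has energy less than $b'-a<\hbar$.
  Suppose that it leaves $D'$.
  Then it passes through a point at distance $7R/2$ from the center.
  Its part in the ball of radius $R/2$ about that point is a proper non-constant holomorphic curve.
  By the monotonicity lemma this part has area at least $\hbar$, which is impossible.
  So all these trajectories stay in $D'$.
  The same holds on $T^{2n}$ for every window of the same length.
  There is no bubbling, since $b'-a<\varpi$.

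  A trajectory in $D'$ preserves the spherical class by which a capping differs from a capping in $D'$.
  Its sign is determined by Cauchy--Riemann operators which involve only the data in $D'$.
  Hence the filtered complex of $M$ for the window $(a,b')$ is a direct sum of shifted copies of the complexes of $T^{2n}$ for the windows $(a+j\varpi,b'+j\varpi)$, $j\in\ZZ$.
  Thus \eqref{eq:window} is a direct sum of copies of the maps
  \begin{equation}\label{eq:windowT}
    HF^{(a+j\varpi,\,b+j\varpi)}(H)\to HF^{(a'+j\varpi,\,b'+j\varpi)}(H)
  \end{equation}
  on $T^{2n}$.

  By (T2) and (T3), the infinite bars of $H$ on $T^{2n}$ start in $[-\ep,\ep]$.
  This interval meets none of the windows, because $\varpi>10\ep$.
  The finite bars have length at most $\ep$, which is less than both $a'-a$ and $b'-b$.
  Hence no bar contributes to \eqref{eq:windowT}.
  So \eqref{eq:window} is zero, a contradiction.
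\end{proof}

\subsection{Weak approximation}

To pass from one approximable element to all elements, we use the simplicity of $G$, as Eliashberg and Polterovich did for bi-invariant pseudo-metrics \cite{ElP}.

\begin{proof}[Proof of Theorem $\ref{thm:main}$]
  For an index $i$ and a set $J\subset\{1,\dots,r\}\setminus\{i\}$, let $N(i,J)$ be the set of those $g\in\tG$ for which there is a sequence $\chi_k\in\tG$ with
  \[
    \|\chi_kg^{-1}\|_{\KK_i}\to0,\qquad\|\chi_k\|_{\KK_j}\to0\quad(j\in J).
  \]
  Since the pseudo-norms are conjugation-invariant, $N(i,J)$ is a normal subgroup of $\tG$.
  We claim that $N(i,J)=\tG$.

  Suppose first that $J=\{j\}$ and $\chr\KK_i>0$.
  By Corollary \ref{cor:ball} and Proposition \ref{prop:local}, the subgroup $N(i,J)$ contains the class of $\{\theta_s\}$, whose image in $G$ is non-trivial.
  As $G$ is simple, $\tG=N(i,J)\cdot\pi_1(G)$.
  So $\tG/N(i,J)$ is abelian, and it is trivial because $\tG$ is perfect.

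  Suppose next that $J=\{j\}$ and $\chr\KK_i=0$.
  Then $\chr\KK_j>0$, so every $g$ lies in $N(j,\{i\})$.
  If $\chi_k$ is a corresponding sequence, then the sequence $g\chi_k^{-1}$ shows that $g\in N(i,\{j\})$.

  Taking commutators of approximating sequences, we find
  \[
    [N(i,J),N(i,J')]\subset N(i,J\cup J').
  \]
  Since $\tG$ is perfect, the claim follows by induction on the size of $J$.

  Now choose $h_i\in\tG$ with $\|h_ig_i^{-1}\|_{\KK_i}<\ep/r$ and $\|h_i\|_{\KK_j}<\ep/r$ for all $j\neq i$.
  The product $g=h_1\cdots h_r$ has the required property.
  The last assertion of the theorem follows from \eqref{eq:lip}.
\end{proof}

\section{Independence of Calabi quasi-morphisms}\label{sec:qm}

We begin with the algebraic fact used in the definition of $\mu_p$.

\begin{lemma}\label{lem:modp}
  If $QH(M;\CC)$ has a field summand, then so does $QH(M;\FF_p)$ for all but finitely many primes $p$.
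\end{lemma}

\begin{proof}
  Let $m$ be the order of the torsion subgroup of $H_*(M;\ZZ)$, and put $\mathcal{R}=\ZZ((s))[1/m]$.
  By semipositivity, the quantum product is defined over the integers \cite{MS}.
  So $QH(M;\CC)$ and $QH(M;\FF_p)$, for $p\nmid m$, arise by base change from one commutative $\mathcal{R}$-algebra $\mathcal{A}$ which is free of finite rank.

  In characteristic zero, a finite-dimensional commutative algebra has a field summand if and only if its spectrum has an \'etale point.
  This condition is unaffected by field extensions.
  Hence $\mathcal{A}$ has a field summand over the fraction field of $\mathcal{R}$; let $e$ be its unit.
  After inverting a suitable non-zero $d\in\ZZ((s))$, the element $e$ belongs to $\mathcal{A}$, and $e\mathcal{A}$ is free with a trace form of invertible discriminant.

  For all but finitely many $p$, the image of $md$ in $\FF_p((s))$ is non-zero.
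  For these primes, $QH(M;\FF_p)$ has a non-zero summand with non-degenerate trace form.
  Such a summand is a product of fields.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{thm:qm}$]
  By conjugation invariance, $\|g^{-k}(g')^k\|_{\FF_p}\leq k\|g^{-1}g'\|_{\FF_p}$.
  So \eqref{eq:lip} gives
  \begin{equation}\label{eq:mulip}
    |\mu_p(g)-\mu_p(g')|\leq\|g^{-1}g'\|_{\FF_p}.
  \end{equation}

  We first prove (1).
  Put $\mu=\sum_pa_p\mu_p$ and $\delta\mu(f,g)=\mu(f)+\mu(g)-\mu(fg)$.
  Clearly $D(\mu)\leq\sum_p|a_p|D(\mu_p)$.
  Let $\ep>0$.
  Since $\delta\mu_p(g^{-1},f^{-1})=-\delta\mu_p(f,g)$, we can choose $f_p,g_p\in\tG$ with
  \[
    a_p\,\delta\mu_p(f_p,g_p)\geq|a_p|\,(D(\mu_p)-\ep).
  \]
  By Theorem \ref{thm:main}, there are $f,g\in\tG$ such that $\|f^{-1}f_p\|_{\FF_p}<\ep$ and $\|g^{-1}g_p\|_{\FF_p}<\ep$ for all $p$ with $a_p\neq0$.
  Then $fg$ is $2\ep$-close to $f_pg_p$ over $\FF_p$, and \eqref{eq:mulip} gives
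  \[
    \delta\mu(f,g)\geq\sum_p|a_p|\,(D(\mu_p)-5\ep).
  \]
  This proves the formula for the defect.
  Each $\mu_p$ is non-zero by Theorem \ref{thm:EP}, and $\tG$ is perfect, so $D(\mu_p)>0$.
  Hence the $\mu_p$ are linearly independent.

  Assertion (2) follows from (1) and Theorem \ref{thm:KM}.

  For (3), we recall why $\mu_p$ agrees with $I$ on $\pi_1(G)$ (compare \cite{EP09}).
  Let $\alpha\in\pi_1(G)$ be generated by a Hamiltonian of mean zero.
  By definition, $I(\alpha)$ is the action of any capped orbit of $\alpha$ minus a fixed multiple of its mean index.
  The number $c_{\FF_p}([M],\alpha)$ is the action of a capped orbit whose mean index has absolute value at most $2n$.
  So $c_{\FF_p}([M],\cdot)-I$ is bounded on $\pi_1(G)$.
  If $e$ is the idempotent defining $\mu_p$, the triangle inequality gives
  \[
    -c_{\FF_p}([M],\alpha^{-k})\leq c_{\FF_p}(e,\alpha^k)-c_{\FF_p}(e,\id)\leq c_{\FF_p}([M],\alpha^k).
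  \]
  Dividing by $k$ and letting $k\to\infty$, we obtain $\mu_p(\alpha)=I(\alpha)$.

  Thus $\mu_p-\mu_q$ vanishes on $\pi_1(G)$ and descends to $G$.
  For fixed $q$, these differences with $p\neq q$ are linearly independent by (1).
\end{proof}

\begin{proof}[Proof of Corollary $\ref{cor:class}$]
  Assertion (1) follows from Theorem \ref{thm:KM}, Theorem \ref{thm:qm} (1) and the equality $\mu_p|_{\pi_1(G)}=I$ just proved.

  For (2), take linearly independent $\nu_1,\dots,\nu_r\in Q(G)$ of the form $\mu_p-\mu_q$.
  They are Lipschitz for the Hofer metric by \eqref{eq:mulip}.
  Choose $g_1,\dots,g_r\in G$ such that the matrix $(\nu_i(g_j))$ is invertible.
  The map $(k_1,\dots,k_r)\mapsto g_1^{k_1}\cdots g_r^{k_r}$ is Lipschitz, because the Hofer metric is bi-invariant.
  Its composite with $(\nu_1,\dots,\nu_r)$ is at bounded distance from an invertible linear map.
  Hence it is a quasi-isometric embedding.
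\end{proof}

\end{document}
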